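\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\pt}{\mathfrak{p}}

\title{The structure of well-quasi-ordered graph classes\\ of bounded clique-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Atminas, Lozin and Razgon proved that a hereditary class without large bicliques can be
well-quasi-ordered by the induced subgraph relation only if it has bounded treewidth. This
condition is far from sufficient. We give a necessary and sufficient condition, valid for all
hereditary classes of bounded clique-width. Such a class is well-quasi-ordered if and only if
its graphs arise from a \emph{labelled} well-quasi-ordered class of skeletons by replacing the
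nodes with twisted paths that spell factors of finitely many ultimately uniformly recurrent words.
Otherwise, the class contains an infinite antichain of twisted paths over a finite alphabet.

For graphs without large bicliques the answer is fully explicit: a graph of bounded treedepth,
with paths attached to it according to finitely many such words.
\end{abstract}

{\it MSC codes:} 05C75 Structural characterization of families of graphs;
06A07 Combinatorics of partially ordered sets; 68R15 Combinatorics on words.

\section{Introduction}

A class of finite graphs is \emph{well-quasi-ordered} (wqo) by the induced subgraph relation if it
contains no infinite antichain. The cycles show that the class of all graphs is not wqo, and it is
an old problem to tell which classes are. Ding \cite{Ding} solved it for classes closed under taking
arbitrary subgraphs. We study it for \emph{hereditary} classes, that is, classes closed under
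vertex deletion.

Much of the work on this problem goes back to Daligault, Rao and Thomass\'e \cite{DRT}, who asked
whether hereditary wqo classes have bounded clique-width. Atminas, Lozin and Razgon \cite{ALR}
showed that they do, and even have bounded treewidth, when some biclique $K_{q,q}$ is excluded as a
subgraph. In general the answer is negative \cite{LRZ}. The picture is cleaner for \emph{labelled}
wqo classes, which remain wqo when the vertices carry labels. Duron, M\"ahlmann and Toru\'nczyk
\cite{DMT} recently proved that these have bounded clique-width, and Dumas and Lopez \cite{DL}
characterized them among the hereditary classes of bounded clique-width.

These results leave the original, unlabelled problem open, even for bounded treewidth. Linear
forests are wqo but not labelled wqo. Pouzet and Zaguia \cite{PZ} built continuum many wqo
classes from paths and uniformly recurrent words, and related examples appear in
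\cite{AB,BEV,OPZ}.

In the present paper, we solve the problem for all hereditary classes of bounded clique-width, by
showing that labelled well-quasi-order and uniform recurrence together account for every example.
The building blocks are twisted paths, which we call \emph{strands}. The vertices of a strand are
the positions of a word, adjacency is determined by the letters and their order, and it is then
reversed between consecutive positions. Our main result (Theorem~\ref{thm:main}) is a dichotomy for
a hereditary class $X$ of bounded clique-width. Either $X$ contains an infinite antichain of
strands over a finite alphabet, or its graphs are obtained from a labelled wqo class of skeletons
by inflating the nodes into strands that spell factors of finitely many ultimately uniformly
recurrent words. In the second case $X$ is wqo.

Together with \cite{DMT}, this describes exactly the wqo classes for which the question of
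\cite{DRT} has a positive answer (Corollary~\ref{cor:DRT}). Together with \cite{ALR}, it gives an
explicit description of all hereditary wqo classes without large bicliques
(Theorem~\ref{thm:sparse}). We do not describe the wqo classes of unbounded clique-width.

The main difficulty is that the letters and the order of a strand are not part of the graph, so an
embedding need not respect them. We prove that long strands are nevertheless rigid. We then use
the absence of antichains to control, in turn, how a strand is attached to the rest of the graph,
which words it can spell, and how it can end.

Section~\ref{sec:basic} fixes the terminology. Section~\ref{sec:strands} contains auxiliary results
on strands, Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:sparse} treats
graphs without large bicliques.

\section{Notations and definitions}
\label{sec:basic}

Graphs are finite and simple. For distinct vertices $u,v$, let $A(u,v)\in GF(2)$ be $1$ if they are
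adjacent and $0$ otherwise. A third vertex $x$ \emph{distinguishes} $u$ and $v$ if
$A(x,u)\ne A(x,v)$.

The \emph{cut-rank} of $U\subseteq V(G)$ is the rank over $GF(2)$ of the matrix $(A(u,v))$ with
$u\in U$ and $v\notin U$. A matrix of rank $r$ has at most $2^r$ distinct rows and at most $2^r$
distinct columns. A graph has \emph{rank-width} at most $r$ if its vertices are the leaves of a
subcubic tree in which every edge defines a cut of rank at most $r$. A class has bounded
clique-width if and only if it has bounded rank-width \cite{OS}. It has bounded \emph{linear}
clique-width if and only if its graphs have vertex orderings whose prefixes have bounded cut-rank.

We use the following standard facts. Every infinite sequence in a wqo has an infinite
non-decreasing subsequence. Every wqo is a finite union of directed subsets. Finite products of
wqos are wqo, and so is the set of finite sequences over a wqo (Higman's lemma \cite{Higman}).

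A class is \emph{labelled wqo} if, for every wqo set of labels, its vertex-labelled members are wqo
under the embeddings that send each vertex to one with a greater or equal label. This property
passes to the class of all induced subgraphs, since deleted vertices can be given a new label.

A \emph{factor} of a word is a finite block of consecutive letters. A language over a finite
alphabet is \emph{uniformly recurrent} if it is infinite, it is closed under factors, and each of
its words is a factor of all its sufficiently long words. An infinite word
$\omega=\omega_1\omega_2\ldots$ is uniformly recurrent if its factors form such a language. It is
\emph{ultimately} uniformly recurrent if it has a uniformly recurrent suffix. The set of factors of
any infinite word over a finite alphabet contains a uniformly recurrent language
(see \cite{Furstenberg}).

\begin{definition}
A sequence $p_1\ldots p_n$ of distinct vertices is a \emph{$k$-strand} if there are an alphabet
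$\Sigma$ with at most $k$ letters, a colouring $c$ of the sequence by $\Sigma$, and a \emph{rule}
$R:\Sigma^2\to GF(2)$ such that, for all $i<j$,
\begin{equation}\label{eq:strand}
A(p_i,p_j)=R(c(p_i),c(p_j))+[j=i+1].
\end{equation}
The strand \emph{spells} the word $c(p_1)\ldots c(p_n)$. A \emph{$k$-strand graph} is a graph whose
whole vertex set can be ordered as a $k$-strand.
\end{definition}

Here $[j=i+1]$ is $1$ if $j=i+1$ and $0$ otherwise. Without this term, (\ref{eq:strand}) defines the
letter graphs of Petkov\v{s}ek \cite{Petkovsek}. Chordless paths are $1$-strands. Strands with a
symmetric rule occur in \cite{ACFL,AB}, and the graphs coded by binary words in \cite{OPZ} are
$2$-strand graphs.

The \emph{length} of a sequence is its number of terms, and an \emph{interval} is a block of
consecutive terms. We often identify a sequence with its vertex set.

\begin{claim}\label{claim:add}
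The intervals and the reverse of a $k$-strand are $k$-strands. Appending any new vertex to a
$k$-strand gives a $(2k+1)$-strand.
\end{claim}

For the reverse, transpose the rule. To append $x$, give it a new colour and refine the colour of
$p_i$ by the value $A(p_i,x)+[i=n]$.

A \emph{skeleton} $S$ over $\Sigma$ is a finite set of nodes with a map
$S_{xy}:\Sigma^2\to GF(2)$ for every two distinct nodes $x,y$, where $S_{xy}(a,b)=S_{yx}(b,a)$. An
embedding of skeletons is an injection that preserves these maps. Labelled wqo classes of skeletons
are defined as for graphs.

Given a rule $R$ and a non-empty word $w_x$ for each node $x$, the \emph{inflation} of $S$ is the
following graph. Each node $x$ becomes a strand with rule $R$ that spells $w_x$. For $x\ne y$, a
vertex of colour $a$ in the strand of $x$ is adjacent to a vertex of colour $b$ in the strand of $y$
exactly when $S_{xy}(a,b)=1$.

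\begin{definition}
A class $X$ is \emph{recurrent} if there are a finite alphabet $\Sigma$, a rule $R$, a finite set
$\cal W$ of ultimately uniformly recurrent words over $\Sigma$, and a labelled wqo class $\cal S$
of skeletons over $\Sigma$, such that every graph in $X$ is an inflation of a member of $\cal S$ by
factors of words in $\cal W$.
\end{definition}

For example, subdivided stars form a recurrent class, with $R=0$ and ${\cal W}=\{abbb\ldots\}$. The
centre is a strand of length one, and it is adjacent to the letter $a$ of each leg.

\section{Long strands in graphs of bounded clique-width}
\label{sec:strands}

In this section we show that a strand is hard to take apart, and that long strands are present
whenever labelled well-quasi-order fails. We write $O_k(1)$ for a number bounded in terms of $k$.

\begin{lemma}\label{lem:cut}
A set of cut-rank at most $r$ separates at most $k2^{r+1}$ pairs of consecutive vertices of a
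$k$-strand.
\end{lemma}

\begin{proof}
Otherwise there are separated pairs $p_ip_{i+1}$ and $p_jp_{j+1}$, with $i<j$, such that $p_{i+1}$
and $p_{j+1}$ have the same colour, lie on the same side, and have the same neighbours on the other
side. But $p_i$ lies on the other side, and it distinguishes them by (\ref{eq:strand}).
\end{proof}

\begin{lemma}\label{lem:gap}
Let $Z_1,\ldots,Z_m$ be disjoint vertex sets, with a $k$-colouring $c'$ and a rule $R'$ such that
$A(u,v)=R'(c'(u),c'(v))$ whenever $u\in Z_a$, $v\in Z_b$ and $a<b$. Then a $k$-strand contained in
their union meets $O_k(1)$ of them.
\end{lemma}

\begin{proof}
Let $p_i\in Z_{z(i)}$. A \emph{jump} is a pair $p_ip_{i+1}$ with $z(i)\ne z(i+1)$. Its \emph{type}
consists of its direction (up or down) and both colours of both of its vertices. Take two jumps of
the same type, at positions $i<j$. By (\ref{eq:strand}), $p_i$ distinguishes $p_{i+1}$ and
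$p_{j+1}$. For upward jumps this forces $z(j+1)\le z(i)$, so the later jump starts strictly lower
and ends strictly lower than the earlier one. For downward jumps, the later one starts and ends
strictly higher.

Hence no type is repeated in a run of successive jumps with the same direction. Moreover, the same
ordered pair of types cannot occur at two changes of direction, because the second change would
take place both lower and higher than the first. So there are $O_k(1)$ jumps.
\end{proof}

A \emph{$k$-layering} of $G$ is an ordered partition of $V(G)$ into layers $B_0,B_1,\ldots$, with a
$k$-colouring $c$ and a rule $R$, such that $A(u,v)=R(c(u),c(v))$ whenever $u\in B_a$, $v\in B_b$
and $b\ge a+2$.

Let $\emptyset=U_0\subseteq U_1\subseteq\cdots\subseteq U_n$ be sets of cut-rank at most $r$. Let
$\lambda_i:U_i\to\{1,\ldots,2^r\}$ number the classes of vertices of $U_i$ with equal
neighbourhoods outside $U_i$. Choose maps $f_i$ from $\{1,\ldots,2^r\}$ to itself such that
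$\lambda_i=f_i\circ\lambda_{i-1}$ on $U_{i-1}$, and put $f_{i,j}=f_j\circ\cdots\circ f_{i+1}$.

\begin{lemma}\label{lem:layer}
Suppose $i_0<\cdots<i_m$ and all the maps $f_{i_a,i_b}$ with $a<b$ are equal to one map $f$. Then
the sets $B_0=U_{i_0}$, $B_a=U_{i_a}\setminus U_{i_{a-1}}$ for $1\le a\le m$, and
$B_{m+1}=V(G)\setminus U_{i_m}$ form an $O_r(1)$-layering.
\end{lemma}

\begin{proof}
Colour $u\in B_a$ by the pair consisting of $f(\lambda_{i_a}(u))$ and the set of values of
$\lambda_{i_{a-1}}$ on the neighbours of $u$ in $U_{i_{a-1}}$. An undefined entry is chosen
arbitrarily. If $v\in B_b$ with $b\ge a+2$, then $\lambda_{i_{b-1}}(u)=f(\lambda_{i_a}(u))$. So $u$
and $v$ are adjacent exactly when the first entry of $u$ belongs to the second entry of $v$.
\end{proof}

We need the following result of Dumas and Lopez \cite[Theorems 5 and 6 of the arXiv version]{DL}.

\begin{theorem}[\cite{DL}]\label{thm:DL}
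A hereditary class of bounded clique-width is labelled wqo if each of its subclasses of bounded
linear clique-width is wqo with two incomparable labels.
\end{theorem}

The next theorem puts their path obstruction into the form that we use. Factorization forests were
applied to this subject by Lopez \cite{Lopez}, and a similar use of strong components appears for
permutations in \cite{BBR}.

\begin{theorem}\label{thm:labelled}
Let $Y$ be a hereditary class of bounded clique-width. If, for every $k$, the $k$-strands in graphs
of $Y$ have bounded length, then $Y$ is labelled wqo.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:DL}, it suffices to consider the graphs of $Y$ that have a vertex ordering whose
prefixes $U_i$ have cut-rank at most a fixed $r$. Apply Simon's theorem \cite{Simon} to the word
$f_1\ldots f_n$. It gives a tree of height $O_r(1)$ that recursively splits the ordering into
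intervals, down to single vertices. Each internal node either has two children, or has children
that all evaluate to the same idempotent map. Let $Y_h$ consist of the induced subgraphs contained
in nodes of height at most $h$. We show by induction that $Y_h$ is labelled wqo. This is clear for
$h=0$.

Intervals have cut-rank at most $2r$. So the vertices of each child can be given $4^r$ labels that
determine the adjacency between different children. For a bounded number of children there are only
finitely many possible adjacency tables. By the induction hypothesis and closure under products, the
induced subgraphs that lie within a bounded number of children form a labelled wqo class. This
settles the nodes with two children.

At any other node, the children are consecutive layers of an $O_r(1)$-layering, by
Lemma~\ref{lem:layer}. On the vertices of the node, draw an arc $u\to v$ whenever
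$A(u,v)\ne R(c(v),c(u))$. A shortest directed path is a strand with the transposed rule, so its
length is bounded. An arc descends by at most one layer. Hence every strong component lies within a
bounded number of children.

Order the strong components so that no arc leads to an earlier component. Then
$A(u,v)=R(c(u),c(v))$ whenever $u$ lies in an earlier component than $v$. We add the colours to the
labels and apply Higman's lemma to the sequences of components.
\end{proof}

\section{Main result}
\label{sec:main}

Theorem~\ref{thm:labelled} says nothing about classes that do contain long strands. The following
theorem, the main result of the paper, determines when such a class is wqo.

\begin{theorem}\label{thm:main}
For a hereditary class $X$ of bounded clique-width, the following are equivalent.
\begin{itemize}
\item[(i)] $X$ is well-quasi-ordered by the induced subgraph relation.
\item[(ii)] For every $k$, the class $X$ contains no infinite antichain of $k$-strand graphs.
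\item[(iii)] $X$ is recurrent.
\end{itemize}
\end{theorem}

The prefixes of a $k$-strand graph have cut-rank at most $k+1$. So the theorem contains the
unlabelled counterpart of Theorem~\ref{thm:DL}: a hereditary class of bounded clique-width is wqo if
all its subclasses of bounded linear clique-width are.

\subsection{Plan of the proof}

The substance of the theorem is that (ii) implies (iii). We prove this in four steps.
\begin{itemize}
\item[1.] In Section~\ref{sec:rigid} we show that strands have bounded cut-rank, and that two
strands with many common vertices run along each other.
\item[2.] In Sections~\ref{sec:threads} and~\ref{sec:words} we cut every strand into boundedly many
\emph{segments}, which spell words from finitely many uniformly recurrent languages.
\item[3.] In Section~\ref{sec:tails} we partition the graph into segments that are attached
irregularly at one end at most, so that every strand meets boundedly many parts.
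\item[4.] In Section~\ref{sec:summary} we show that the resulting skeletons are labelled wqo.
\end{itemize}

Until Section~\ref{sec:summary}, $X$ is a hereditary class of rank-width at most $r$ that satisfies
(ii). All graphs belong to $X$, and all bounds may depend on $X$. By Claim~\ref{claim:add},
condition (ii) has the following consequence.
\begin{itemize}
\item[$(*)$] For all $k$ and $m$, the graphs of $X$ that consist of a $k$-strand and at most $m$
other vertices are wqo.
\end{itemize}

\subsection{Rigidity of strands}
\label{sec:rigid}

\begin{lemma}\label{lem:rank}
Every $k$-strand has cut-rank $O_k(1)$. The intersection of two $k$-strands is a union of $O_k(1)$
intervals of either of them.
\end{lemma}

\begin{proof}
The second statement follows from the first and Lemma~\ref{lem:cut}. Suppose the first is false,
and fix a large number $M$. The bounds $O_k(1)$ below do not depend on $M$.

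There are graphs with a $k$-strand $P$ and an arbitrarily large set $Y$ of other vertices whose
neighbourhoods in $P$ are pairwise different. Root a tree witnessing rank-width at most $r$, and
descend it, always choosing a child with the most leaves in $Y$. This gives an arbitrarily long
nested sequence of sets of cut-rank at most $r$ whose successive differences meet $Y$. By Ramsey's
theorem and Lemma~\ref{lem:layer}, we obtain $O_r(1)$-layerings in which arbitrarily many layers
meet $Y$.

Therefore, for each $n$, the class $X$ contains a graph $H_n$ with the following properties. It
consists of a $k$-strand $P_n$ and a set $Y_n$ of $M$ other vertices with pairwise different
neighbourhoods in $P_n$. It has an $O_r(1)$-layering, possibly with empty layers, in which the
vertices of $Y_n$ are more than $n$ layers apart. By $(*)$, we can regard some $H_m$ as an induced
subgraph of some $H_n$ with $n>|H_m|$.

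The layers of $H_n$ that meet $P_m$ form maximal runs of consecutive layers. Each run has fewer
than $n$ layers, and by Lemma~\ref{lem:gap} there are $O_k(1)$ runs. Hence only $O_k(1)$ vertices of
$Y_n$ lie in a run or next to one. The neighbourhood in $P_m$ of any other vertex of $Y_n$ is
determined by its colour and its position relative to the runs. So $Y_n\setminus P_m$ yields
$O_k(1)$ neighbourhoods in $P_m$.

Next, $|P_m\cap Y_n|=O_k(1)$, so $P_m\cap P_n$ is a union of $O_k(1)$ intervals of $P_m$. Apply
Lemma~\ref{lem:gap} to each of these, where the sets $Z_a$ are the maximal intervals of $P_n$
contained in $P_m$. It shows that there are $O_k(1)$ such maximal intervals. By (\ref{eq:strand}),
$P_n\setminus P_m$ yields $O_k(1)$ neighbourhoods in $P_m\cap P_n$, and hence $O_k(1)$
neighbourhoods in $P_m$.

In total, the vertices outside $P_m$ have $O_k(1)$ neighbourhoods in $P_m$. But $Y_m$ alone gives
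$M$ of them, a contradiction for large $M$.
\end{proof}

For $U\subseteq V(G)$, let $U^+$ be obtained by adding to $U$ one \emph{representative} from each
class of outside vertices with the same neighbourhood in $U$. If $U$ has bounded cut-rank, then
$|U^+\setminus U|$ is bounded, and so is the cut-rank of $U^+$.

\begin{lemma}\label{lem:align}
For all $k$ and $\ell$ there is a number $N$ such that any two $k$-strands with at least $N$ common
vertices have a common interval of length $\ell$, traversed in the same or in the opposite order.
\end{lemma}

\begin{proof}
Let the strands be $P$ and $Q$, and let $\pi(v)$ be the position of $v$ in $P$. Give each common
vertex the pair of its two colours.

Fix $s$, and let $U$ be a sufficiently long interval of $Q$ contained in $P$. By
Lemma~\ref{lem:rank}, $U$ contains a long interval of $P$. Inside it, choose many long intervals of
$P$ with gaps between them. By Lemma~\ref{lem:rank} again, each contains an interval of $Q$ of
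length $s+2$, from which we remove the two ends. Two of the resulting intervals have the same
sequence of colours. Call them $W$ and $W'$, with $W$ first in $Q$. In each of $P$ and $Q$, one of
them lies entirely before the other, with a gap between them.

Let $u$ be followed by $v$ in $W$, and let $v'$ be the vertex of $W'$ corresponding to $v$.
Equation (\ref{eq:strand}) for $Q$ shows that $u$ distinguishes $v$ and $v'$. Equation
(\ref{eq:strand}) for $P$ then gives
\begin{itemize}
\item $\pi(v)\le\pi(u)+1$ if $W'$ follows $W$ in $P$;
\item $\pi(v)\ge\pi(u)-1$ if $W'$ precedes $W$ in $P$.
\end{itemize}

If $N$ is large, then $P\cap Q$ contains a long interval of $Q$. So, after reversing $P$ if
necessary, we find a long interval of $Q$ along which $\pi$ grows by at most $1$ at each step.
Repeat the construction inside this interval, with $s=\ell$.

If $W'$ precedes $W$ in $P$, then $\pi$ changes by $\pm1$ at each step of $W$. As $\pi$ is injective,
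$W$ is a common interval. If $W'$ follows $W$, then $\pi$ passes from some value $x$ to a value at
least $x+\ell$. A downward step before it reaches $x+\ell$ would force it to repeat a value.
So it takes the values $x,x+1,\ldots,x+\ell$ in succession.
\end{proof}

\subsection{Threads and segments}
\label{sec:threads}

We first introduce a local notion that does not involve colours.

\begin{definition}
Let $\rho\ge2$. A sequence of distinct vertices is a \emph{$\rho$-thread} of $G$ if every interval
of length $\rho+2$, read in either direction as $w_0\ldots w_{\rho+1}$, has the following property.
For some $h$ with $1\le h<\rho$, the vertex $w_{\rho+1}$ distinguishes $w_h$ and $w_\rho$, and it is
the only vertex of $G$ outside $\{w_0,\ldots,w_\rho\}$ that does so.
\end{definition}

We fix one such $w_h$ and call it a \emph{mate} of $w_\rho$. In a $\rho$-thread $q_1\ldots q_n$, the
vertex $q_j$ has a left mate if $\rho<j<n$, and a right mate if $1<j\le n-\rho$.

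\begin{lemma}\label{lem:thread}
Every $\rho$-thread is an $O_\rho(1)$-strand.
\end{lemma}

\begin{proof}
For $\rho<i\le n-\rho$, follow left mates from $q_i$ until a vertex $a_i$ among the first $\rho$ is
reached. Follow right mates from $q_i$ until a vertex $b_i$ among the last $\rho$ is reached. For
$\rho<i<j\le n-\rho$ we have
\[
A(q_i,q_j)=A(a_i,q_j)+[j=i+1]=A(a_i,b_j)+[j=i+1].
\]
So the colours $(a_i,b_i)$ make these vertices a $\rho^2$-strand. Add the remaining vertices by
Claim~\ref{claim:add}.
\end{proof}

\begin{lemma}\label{lem:follow}
Let $w_0\ldots w_\rho x$ be an interval of a $\rho$-thread of $G$, and let $w_0\ldots w_\rho y$ be
an interval of a sequence $P$ in $G$. Then $x=y$ in each of the following cases:
\begin{itemize}
\item[(a)] $P$ is a strand in which the colour of $y$ occurs at least twice after $y$;
\item[(b)] $P$ is a $\rho$-thread with at least $2\rho$ vertices after $y$.
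\end{itemize}
In (a), it is enough that $G$ contains the subgraph induced by $w_0,\ldots,w_\rho,y$ and the two
later vertices.
\end{lemma}

\begin{proof}
In case (a), let $y'$ and $y''$ be the two later vertices. In case (b), let $y'$ be the right mate
of $y$, and let $y''$ be the right mate of $y'$. In both cases, the neighbourhoods of $y'$ and of
$y''$ in $\{w_0,\ldots,w_\rho\}$ differ from that of $y$ exactly at $w_\rho$. Let $w_h$ be the mate
of $w_\rho$ in the first thread. If $y$ did not distinguish $w_h$ and $w_\rho$, then both $y'$ and
$y''$ would, which is impossible. So $y$ distinguishes them, and $y=x$.
\end{proof}

A \emph{pattern} is a triple $\pt=(\Sigma,R,L)$, where $R$ is a rule on the finite alphabet $\Sigma$
and $L$ is a uniformly recurrent language that uses all of $\Sigma$. Its \emph{reverse} is obtained
by transposing $R$ and reversing the words of $L$. Choose $\rho(\pt)\ge2$ so that every word of $L$
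of length $\rho(\pt)-1$ contains every letter.

\begin{definition}
A \emph{$\pt$-segment} of $G$ is a strand with rule $R$ that spells a word of $L$, such that no
outside vertex distinguishes two of its vertices that have the same colour and are not ends.
\end{definition}

The following properties are immediate from the definitions.

\begin{claim}\label{claim:seg}
Single vertices, and intervals of $\pt$-segments, are $\pt$-segments. A $\pt$-segment is a
$\rho$-thread for every $\rho\ge\rho(\pt)$. It remains a $\pt$-segment in every induced subgraph
that contains it. A $\pt$-segment of $G[U^+]$ that lies in $U$ is a $\pt$-segment of $G$.
\end{claim}

\subsection{From strands to segments}
\label{sec:words}

A strand is \emph{$(\pt,t)$-local} if each of its intervals of length at most $t$, read in a
suitable direction, is a $\pt$-segment. For $t\ge\rho(\pt)+2$, such a strand is a
$\rho(\pt)$-thread.

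\begin{lemma}\label{lem:local}
For all $k$ and $\pt$ there is $t\ge\rho(\pt)+2$ such that the vertex set of every $(\pt,t)$-local
$k$-strand can be partitioned into at most $t$ $\pt$-segments.
\end{lemma}

\begin{proof}
Otherwise, for each large $t$, take a counterexample $P_t$ in a graph $G_t$, and put
$H_t=G_t[P_t^+]$. By Lemma~\ref{lem:rank} and $(*)$, there are arbitrarily large $s$ for which $H_s$
is an induced subgraph of some $H_t$ with $t>|H_s|$.

By Lemma~\ref{lem:rank}, $P_s$ consists of $O_k(1)$ vertices outside $P_t$ and $O_k(1)$ intervals of
$P_t$. These intervals are shorter than $t$, so they are $\pt$-segments of $G_t$. By
Claim~\ref{claim:seg} they are $\pt$-segments of $H_s$, and then of $G_s$. For large $s$, this
contradicts the choice of $P_s$.
\end{proof}

Call a vertex of a coloured strand \emph{exceptional} if it is one of the first two or the last two
vertices of its colour. A $k$-strand has at most $4k$ exceptional vertices, and they include its
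ends.

\begin{lemma}\label{lem:extend}
For all $k$, $\pt$ and $t\ge\rho(\pt)+2$ there is a number $n$ with the following property. Every
maximal $(\pt,t)$-local interval of length at least $n$ in a $k$-strand contains an exceptional
vertex or is next to one.
\end{lemma}

\begin{proof}
Suppose there are arbitrarily long counterexamples. For a counterexample $I$ in a graph $G$, let
$x$ and $y$ be the vertices of the strand just before and just after $I$. Let $U$ consist of $xIy$
and all the exceptional vertices, and put $H=G[U^+]$. Then $H$ has $O_k(1)$ vertices outside $I$.
For each vertex of $xIy$, it contains two earlier and two later vertices of the same colour.

By $(*)$, there are counterexamples $(I,H)$ and $(I',H')$ such that $I$ is as long as we wish,
$|I'|>3|H|$, and $H$ is an induced subgraph of $H'$. All but $O_k(1)$ vertices of $I$ lie in $I'$.
By Lemma~\ref{lem:align}, $I$ and $I'$ have a common interval of length $t$. On one side of it, $I'$
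has more than $|H|$ vertices. By symmetry, assume that this side corresponds to the direction of
$y$.

Since $I'$ is a $\rho(\pt)$-thread of $H'$, Lemma~\ref{lem:follow}(a) extends the common interval
one vertex at a time, through the rest of $I$ and through $y$. Thus the last $t$ vertices of $Iy$
form an interval of $I'$. They are a $\pt$-segment of $H'$, hence of $H$, and hence of $G$. So $Iy$
is $(\pt,t)$-local, contrary to the maximality of $I$.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a finite set $\cal P$ of patterns such that, for every $k$, the vertex set of every
$k$-strand can be partitioned into $O_k(1)$ segments with patterns in $\cal P$.
\end{lemma}

\begin{proof}
We first find a finite set ${\cal P}_k$ that works for one value of $k$. By Lemma~\ref{lem:rank}, we
can refine the colouring of any $k$-strand to $K=O_k(1)$ colours so that no outside vertex
distinguishes two vertices of the same colour. There are finitely many rules on $\{1,\ldots,K\}$,
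so we may fix one of them, $R$.

Consider all patterns $\pt$ whose alphabet is a subset of $\{1,\ldots,K\}$ and whose rule is the
restriction of $R$. For each of them, take $t_\pt$ from Lemma~\ref{lem:local} and then $n_\pt$ from
Lemma~\ref{lem:extend}, both for $K$-strands. Choose a word $w_\pt$ of length $n_\pt$ in the language
of $\pt$. Every infinite word over $\{1,\ldots,K\}$ has some $w_\pt$ as a factor, because its
factors include a uniformly recurrent language. By K\"onig's lemma, there is a number $N$ such that
every word of length $N$ has some $w_\pt$ as a factor. Finitely many patterns suffice for this, and
we put them into ${\cal P}_k$.

An interval that spells $w_\pt$ is a $\pt$-segment. By Lemma~\ref{lem:extend}, it lies in a
$(\pt,t_\pt)$-local interval containing one of at most $12K$ vertices: the exceptional vertices and
those next to them. Any family of intervals through a common vertex is covered by two of its
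members. So $O_k(1)$ local intervals cover all occurrences of the chosen words $w_\pt$. What remains
consists of $O_k(1)$ intervals shorter than $N$, which we split into single vertices. We shorten the
local intervals to make them disjoint, and apply Lemma~\ref{lem:local} to each of them.

We now show that ${\cal P}={\cal P}_{4^r}$ works for every $k$. It suffices to prove that, for each
pattern $\pt$, every sufficiently long $\pt$-segment $Q$ is a $4^r$-strand. Some cut of rank at most
$r$ has at least a third of $Q$ on each side. By Lemma~\ref{lem:cut}, each side contains a long
interval of $Q$. Removing their ends, we obtain two non-consecutive intervals on opposite sides,
each containing every letter. So the rule of $\pt$, viewed as a matrix, has rank at most $r$.
Identifying the letters that have equal rows and equal columns leaves at most $4^r$ letters.
\end{proof}

\subsection{From segments to tails}
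\label{sec:tails}

Fix $\cal P$ as in Lemma~\ref{lem:cover}, close it under reversal, and let $\rho$ be the largest
$\rho(\pt)$ with $\pt\in\cal P$. From now on, a \emph{segment} has its pattern in $\cal P$, and a
\emph{thread} is a $\rho$-thread. Every segment is a thread.

\begin{lemma}\label{lem:tracks}
There is a number $\tau$ such that every graph has a family of pairwise disjoint threads, called
\emph{tracks}, with the following property. If the first $\tau$ and the last $\tau$ vertices of any
thread are removed, then the remaining vertices, if any, lie in one track.
\end{lemma}

\begin{proof}
A vertex has \emph{depth} at least $d$ in a sequence if it has at least $d$ vertices on each side.
By Lemmas~\ref{lem:align} and~\ref{lem:thread}, there is a number $N$ such that two threads with $N$
common vertices have a common interval of length $\rho+1$. Put $s=(N+1)(\rho+2)$ and
$\tau_0=3s+2\rho$. We claim that if $v$ has depth at least $\tau_0$ in two threads $P$ and $Q$, then
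the same two vertices are next to $v$ in both.

Let $P_0$ and $Q_0$ be their intervals of length $2s+1$ centred at $v$. Suppose $|P_0\cap Q_0|<N$.
Then $P_0$ has an interval $P'$ whose ends are not in $Q_0$ and in which $v$ has depth at least
$\rho+1$. Also, before $v$, the sequence $Q_0$ has $\rho+1$ consecutive vertices outside $P_0$. Let
$x$ be the first vertex of $Q_0$ after them that lies in $P'$. Let $W$ consist of the $\rho+1$
vertices just before $x$ in $Q_0$, so that $W\cap P'=\emptyset$.

As $x$ is not an end of $P'$, it has a mate $x'$ in the thread $P'$, and no vertex outside $P'$
distinguishes $x$ and $x'$. So $x$ and $x'$ distinguish the same pairs in $W$. This is impossible,
since $Q_0$ is a thread. Hence $P_0$ and $Q_0$ have a common interval of length $\rho+1$. By
Lemma~\ref{lem:follow}(b), it extends in both directions to a common interval of $P$ and $Q$ that
covers $P_0$. This proves the claim.

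Put $\tau=\tau_0+\rho+1$. Form an auxiliary graph on the vertices that have depth at least $\tau$ in
some thread. Join two of them if they are consecutive in a thread in which both have depth at least
$\tau_0$. By the claim, this graph has maximum degree at most $2$. Applying the claim repeatedly, we
see that a path $v_0\ldots v_{\rho+1}$ in it is an interval of any thread in which $v_0$ has depth
at least $\tau$. So all paths of the auxiliary graph are threads. We take as tracks one spanning
path from each component.
\end{proof}

A segment is \emph{free} if no outside vertex distinguishes two of its vertices of the same colour,
ends included. In particular, a single vertex is a free segment. A \emph{ray} is an infinite word
$\omega$, together with a pattern in $\cal P$ whose language contains all factors of $\omega$. A
\emph{tail} along this ray is a segment with that pattern such that
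\begin{itemize}
\item it spells a prefix of $\omega$, and
\item no outside vertex distinguishes two of its vertices of the same colour, unless one of them is
its first vertex.
\end{itemize}
The first vertex of a tail is its \emph{anchor}.

\begin{lemma}\label{lem:partition}
There is a finite set of rays such that every graph can be partitioned into free segments and tails
along these rays, in such a way that every $k$-strand meets $O_k(1)$ parts.
\end{lemma}

\begin{proof}
For a track $T$ of a graph $G$, put $Z_0=T$, $Z_{i+1}=Z_i^+$ and $H(T)=G[Z_{\tau+2}]$. By
Lemmas~\ref{lem:thread} and~\ref{lem:rank} and Claim~\ref{claim:add}, all the graphs $H(T)$ are
$K$-strand graphs for one constant $K$. So they form a wqo family $\cal H$.

\medskip\noindent
{\it Step 1: each $H\in\cal H$ can be partitioned into $O(1)$ free segments and tails of $H$, with
finitely many rays in all.}

The family $\cal H$ is a finite union of directed families, and we treat each of them separately.
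It is countable up to isomorphism, so it has a non-decreasing sequence $H_1,H_2,\ldots$ such that
each of its members embeds in all sufficiently late $H_n$. By Lemma~\ref{lem:cover}, partition each
$H_n$ into $O(1)$ segments. Passing to a subsequence, we may assume that the number of segments is
constant and that, for each $i$, the $i$th segment has a constant pattern. We may also assume that
either its length is constant, or its length tends to infinity and the words read from its two
ends converge letter by letter. The limits are our rays.

Given $H$ in the directed family, embed it in a late $H_n$. We choose $n$ so that each growing
segment $Q$ has more than $|H|$ vertices, and agrees with its limit rays on $|H|$ letters from each
end. By Lemma~\ref{lem:rank}, $V(H)$ meets $Q$ in $O(1)$ maximal intervals. None of them contains
both ends of $Q$, and the vertices of $Q$ next to such an interval are absent from $H$. So an
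interval that contains an end of $Q$ is a tail of $H$ anchored there, and any other is a free
segment of $H$. The remaining $O(1)$ vertices of $H$ become single parts.

\medskip
Call a part of $H(T)$ \emph{large} if it has an interval of length $20(\tau+1)\rho$ contained in
$T$. By Lemma~\ref{lem:rank}, the large parts cover all but $O(1)$ vertices of $T$.

\medskip\noindent
{\it Step 2: a large part $Q$ of $H(T)$ is a free segment or a tail of $G$, and
$|Q\setminus T|\le2\tau$.}

Suppose $\rho+1$ consecutive vertices of $Q$ lie in $Z_i$, where $i\le\tau$. Then the next vertex of
$Q$ lies in $Z_{i+1}$. Otherwise its representative in $Z_{i+1}\setminus Z_i$ would be a second
vertex distinguishing the same pairs in $Z_i$, although $Q$ is a thread of $H(T)$.

Extend the long interval of $Q$ contained in $T$ to a maximal interval $Q'$ contained in
$Z_{\tau+1}$. By Claim~\ref{claim:seg}, $Q'$ is a segment of $G$. By Lemma~\ref{lem:tracks}, it lies
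in a single track apart from $\tau$ vertices at each end, and this track must be $T$. By the previous
paragraph, the next $\tau+1$ vertices of $Q$ on either side of this middle portion, as far as they
exist, lie in $Z_{\tau+1}$. Hence $Q'=Q$. Every vertex outside $H(T)$ has a representative in
$Z_{\tau+2}\setminus Z_{\tau+1}$, so $Q$ remains a free segment or a tail in $G$.

\medskip\noindent
{\it Step 3: if large parts $Q$ and $Q'$ of different tracks meet, then both are tails, and all
common vertices are among the first $8\tau$ vertices of each.}

By Step 2, $|Q\cap Q'|\le4\tau$. Let $x$ be a common vertex that is not an anchor of $Q$. Let $u$ be
next to $x$ in $Q'$, on a side that has at least $(4\tau+3)\rho$ vertices. We claim that $u\in Q$.

Suppose not. Further along that side, choose a vertex $u'\notin Q$ that has the colour of $u$ in
$Q'$ and is not an end of $Q'$. Choose $x'\in Q\setminus Q'$ that has the colour of $x$ in $Q$ and is
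not an end of $Q$. Then
\[
A(x,u)=A(x',u)=A(x',u')=A(x,u').
\]
This contradicts (\ref{eq:strand}) for $Q'$, and proves the claim.

Now walk along $Q'$ from any common vertex towards its longer side. By the claim, we stay in $Q$
until we reach an anchor of $Q$, and this must happen in fewer than $4\tau$ steps. So $Q$ is a tail,
and its anchor is a common vertex. By symmetry, the same holds for $Q'$. Along $Q'$, every common
vertex, including the anchor of $Q'$, is fewer than $4\tau$ steps from the anchor of $Q$. Step 3
follows for $Q'$, and by symmetry for $Q$.

\medskip
To finish, remove the first $8\tau$ vertices from every large tail. What is left is a tail along the
ray shifted by $8\tau$ letters. The large parts of all the tracks are now pairwise disjoint, and we
make each remaining vertex of $G$ a part by itself. Every track meets $O(1)$ parts. By
Lemma~\ref{lem:tracks}, so does every segment. By Lemma~\ref{lem:cover}, every $k$-strand meets
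$O_k(1)$ parts.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:summary}

Clearly (i) implies (ii).

\medskip\noindent
{\it (ii) implies (iii).}
Partition each $G\in X$ by Lemma~\ref{lem:partition}. Let $\Sigma$ be the disjoint union of the
alphabets of the patterns, together with one new letter for each ray. Recolour each anchor with the
new letter of its ray. Combine the rules into one rule $R$, in which a new letter behaves like the
letter it replaces. Let $\cal W$ contain the rays, with their first letters replaced in this way,
and one infinite word with the language of each pattern.

Every part now spells a factor of a word in $\cal W$, and no vertex outside a part distinguishes two
of its vertices of the same colour. In particular, the parts have cut-rank at most $|\Sigma|$. By
Lemmas~\ref{lem:partition} and~\ref{lem:cut}, there is $\ell>\rho$ such that every $|\Sigma|$-strand
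of length $\ell$ has $\rho+1$ consecutive vertices in one part.

Call a part \emph{long} if it has at least $\ell$ vertices, and split the other parts into single
vertices. These single vertices and the long parts are the nodes of a skeleton $S(G)$. Its maps
record the adjacency between colour classes, and take the value $0$ when a colour is absent. Then
$G$ is an inflation of $S(G)$. It remains to show that these skeletons are labelled wqo.

Let $G^\ell$ be obtained from $G$ by truncating each long part to its first $\ell$ vertices. A
truncated part retains all its colours. Every $k$-strand of $G^\ell$ has length $O_k(1)$. By
Theorem~\ref{thm:labelled}, the induced subgraphs of the graphs $G^\ell$ form a labelled wqo class.

Take an infinite sequence of skeletons $S(G)$ with nodes labelled from a wqo. Label each vertex of
$G^\ell$ by the label of its node, the word spelt by its truncated part, and its position in that
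word. The last two entries take finitely many values and are compared by equality. Some $G^\ell$
has a labelled embedding $\varphi$ into a later $H^\ell$.

Let $Q$ be a truncated long part of $G$. Then $\varphi(Q)$ is a $|\Sigma|$-strand of length $\ell$
whose vertices lie in long parts of $H$. So $\rho+1$ consecutive vertices of $Q$ are mapped into one
long part $Q'$. The next vertex of $Q$, on either side, distinguishes two of them that have the same
colour. As $\varphi$ preserves colours, it is also mapped into $Q'$. Continuing in this way, we see
that $\varphi$ maps $Q$ onto the truncation of $Q'$. Thus $\varphi$ induces an injection on the nodes
that respects their labels and preserves the maps of the skeleton.

\medskip\noindent
{\it (iii) implies (i).}
The factors of an ultimately uniformly recurrent word are wqo by the factor relation. Indeed, those
that start before the uniformly recurrent suffix form finitely many chains, and each factor of the
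suffix occurs in all but finitely many factors of the suffix. So the factors of the words in
$\cal W$ form a wqo, and we may label each node $x$ of a skeleton by its word $w_x$. A labelled
embedding of skeletons gives an embedding of their inflations: map each strand onto an interval of
the target strand that spells the same word. \qed

\medskip
Duron, M\"ahlmann and Toru\'nczyk \cite{DMT} proved that every hereditary class that is wqo with two
incomparable labels has bounded clique-width. With this result, the assumption on clique-width
becomes part of the equivalence.

\begin{corollary}\label{cor:DRT}
A hereditary class is wqo and has bounded clique-width if and only if it is recurrent.
\end{corollary}

\begin{proof}
We only need to bound the rank-width of a recurrent class. Encode $S\in\cal S$ by a graph with
vertices $x$ and $(x,a)$, for all nodes $x$ and letters $a$. Join $x$ to every $(x,a)$. For $x\ne y$,
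join $(x,a)$ to $(y,b)$ when $S_{xy}(a,b)=1$. These graphs are labelled wqo, since a node can carry
a tuple of labels. By \cite{DMT}, their rank-width is at most some $r$.

In a tree witnessing this, replace each leaf $x$ by a caterpillar that lists the strand of $x$ in
order, and discard the other leaves. A cut inside a caterpillar has rank at most $|\Sigma|+1$. An old
cut separates $x$ from some $(x,a)$ for at most $2r$ nodes $x$, because such nodes on the same side
give an identity submatrix. Moving every $(x,a)$ to the side of $x$ therefore raises the rank by at
most $2r|\Sigma|$. The corresponding cut of the inflation is obtained by repeating and deleting rows
and columns, so its rank is at most $r+2r|\Sigma|$.
\end{proof}

\section{Graphs without large bicliques}
\label{sec:sparse}

We now return to the classes studied in \cite{ALR}, in which some $K_{q,q}$ is excluded as a
subgraph. For them the characterization needs no reference to clique-width or to labels. In a rooted
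forest, the roots have depth $1$, and a \emph{branch} is a path from a root to a leaf.

\begin{theorem}\label{thm:sparse}
A hereditary class $X$ without large bicliques is wqo if and only if there are a number $d$ and a
finite set $\cal W$ of ultimately uniformly recurrent words, whose letters are subsets of
$\{1,\ldots,d\}$, with the following property. For every $G\in X$ there is a rooted forest $F$ of
depth at most $d$, with $V(F)\subseteq V(G)$, such that
\begin{itemize}
\item[(a)] every edge of $G$ within $V(F)$ joins a vertex to one of its ancestors;
\item[(b)] every component of $G-V(F)$ is a chordless path whose neighbours in $F$, if any, lie on
one branch;
\item[(c)] each of these paths, read in a suitable direction, spells a factor of a word in $\cal W$,
where the letter of a vertex is the set of depths of its neighbours in $F$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose the condition holds. Label each vertex of $F$ by the set of depths of its adjacent
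ancestors. Represent each path by a new leaf below its deepest neighbour in $F$, or by a new isolated
root if it has no such neighbour. Label this new vertex by the word of the path. Sets are compared
by equality and words by the factor relation, so the labels form a wqo. By repeated use of Higman's
lemma, these labelled forests are wqo under embeddings that preserve roots and parents. Such an
embedding gives an embedding of the graphs.

Conversely, let $X$ be wqo and exclude $K_{q,q}$ as a subgraph. By the main theorem of \cite{ALR},
$X$ has bounded treewidth, and hence bounded clique-width \cite{CO}. Partition $G\in X$ by
Lemma~\ref{lem:partition}, and put $\ell=(2q+2)\rho+1$. A \emph{leg} is a part with at least $\ell$
vertices, with its anchor removed if it is a tail. Let $C$ be the set of vertices outside the legs.

Each letter of its pattern occurs at least $q+1$ times in each half of a leg. As there is no
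$K_{q,q}$, the rule of the pattern is zero, and so the leg is a chordless path. For the same reason,
there are no edges between different legs, and fewer than $q$ vertices outside the part are adjacent
to any given colour class of a leg. So each leg has at most $\Delta$ neighbours in $C$, for a
constant $\Delta$.

Truncate all parts to their first $\ell$ vertices, obtaining $G^\ell$. Truncated legs are connected
and keep all their neighbours in $C$. Chordless paths are $1$-strands, so their length in $G^\ell$ is
bounded. A graph with no $K_{q,q}$ subgraph and no long induced path has no long path
(\cite{GRS}; see also \cite[Theorem 1]{ALR}). Hence a depth-first search forest $F_0$ of $G^\ell$ has
bounded depth. Every edge of $G^\ell$ joins a vertex to an ancestor in $F_0$. So each truncated leg
has a \emph{top} vertex that is an ancestor of all its other vertices, and each neighbour of the leg
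is an ancestor or a descendant of this top.

Assign each $v\in C$ to the highest vertex among $v$ and the tops of the legs adjacent to $v$. At
most $\Delta+1$ vertices are assigned to any vertex of $F_0$. Adjacent vertices of $C$ are assigned
to vertices on one branch. The neighbours of a leg are all assigned to its top or to ancestors of
its top. Replace each vertex of $F_0$ by a path on the vertices assigned to it, suppressing it if
there are none. This gives a forest $F$ on $C$, of bounded depth $d$, that satisfies (a) and (b).

Within a leg, the set of depths of the neighbours of a vertex depends only on its colour. The only
exception is the first vertex of a leg that comes from a tail, which is also adjacent to the anchor.
Take the rays with their first letters deleted, and one infinite word with the language of each
pattern. Apply to these words all maps from letters to subsets of $\{1,\ldots,d\}$, and then change
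the first letter in all possible ways. The resulting set $\cal W$ is finite, consists of ultimately
uniformly recurrent words, and satisfies (c).
\end{proof}

\end{document}
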